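\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cla}[thm]{Claim}
\newtheorem{conj}{Conjecture}
\newtheorem{qu}{Question}

\title{Partitioning into common independent sets\\ without strongly base orderability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the ground set of two matroids can be covered by $k$ independent sets of each. Aharoni and Berger conjectured that it can then be covered by $k+1$ common independent sets. Davies and McDiarmid showed that $k$ sets suffice if both matroids are strongly base orderable, and B\'erczi and Schwarcz extended this to strongly base reorderable matroids. For arbitrary matroids, the best bound in terms of $k$ alone has been $2k$.

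We weaken the exchange assumption in two ways. First, we drop it altogether and prove that $k+O(\sqrt k)$ common independent sets always suffice. This settles the conjecture asymptotically, with no dependence on the size of the ground set. Second, we show that exactly $k$ sets suffice if just one of the matroids is strongly base reorderable, provided that its covering number is large enough compared with that of the other. If the other matroid is a union of two bases, then $k\ge4$ is enough.
\end{abstract}

\section{Introduction}

We use the matroid terminology of \cite{Oxley}. Ground sets are finite and denoted by $E$, and $r$ stands for the rank function. The \textbf{covering number} $\beta(M)$ of a loopless matroid $M$ is the least number of independent sets whose union is $E$. We call $M$, or a subset of $E$, \textbf{$k$-coverable} if it is a union of $k$ independent sets.

For two loopless matroids on $E$, the number $\beta(M_1\cap M_2)$ is defined in the same way using common independent sets. It is at least $\max\{\beta(M_1),\beta(M_2)\}$. K\H{o}nig's edge-coloring theorem is a case of equality, and Rota's basis conjecture \cite{HR} predicts another. Equality fails for $M(K_4)$ and the partition matroid formed by the three perfect matchings of $K_4$, and in general it is hard to decide whether it holds \cite{BS21}. Nevertheless, the gap is expected to be at most one \cite{AB,ABZ}.

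\begin{conj}[Aharoni and Berger]\label{conj:ab}
Let $k=\max\{\beta(M_1),\beta(M_2)\}$. Then $\beta(M_1\cap M_2)\le k+1$, and $\beta(M_1\cap M_2)=k$ whenever $\beta(M_1)\ne\beta(M_2)$.
\end{conj}

Aharoni, Berger and Ziv \cite{ABZ} proved the case $\beta(M_1)=\beta(M_2)=2$. The basic general estimate is the following \cite{AB}.

\begin{thm}[Aharoni and Berger]\label{thm:ab}
If $M_1$ and $M_2$ are $k$-coverable, then $\beta(M_1\cap M_2)\le 2k$.
\end{thm}

Berger and Guo \cite{BG} refined the bound to $\beta(M_1)+\beta(M_2)$, and one more set can be saved if $M_2$ is a partition matroid \cite{AMPZ}. These results keep the factor $2$ when the covering numbers are equal. Montgomery and Sauermann \cite{MS} reached $(1+o(1))k$ in the setting of Rota's conjecture, where $|E|=k^2$. Arndt, Moseley, Pruhs, Swamy and Zlatin \cite{AMPSZ} then proved the bound $k+O(k^{4/5}\log^{1/5}|E|)$ for arbitrary matroids with $k=\Omega(\log|E|)$. To our knowledge, no bound of the form $(2-\delta)k$ was known for all large $k$ and ground sets of unrestricted size.

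Exact results are available under exchange assumptions. A matroid is \textbf{strongly base reorderable} (SBRO) if for any two bases $A,B$ there are bases $A',B'$ with $A'\cap B'=A\cap B$ and $A'\cup B'=A\cup B$, and a bijection $\varphi\colon A'\setminus B'\to B'\setminus A'$, such that $(A'\setminus X)\cup\varphi(X)$ is a basis for all $X\subseteq A'\setminus B'$. It is \textbf{strongly base orderable} if one can always take $A'=A$ and $B'=B$; partition matroids and gammoids are examples. B\'erczi and Schwarcz \cite{BS23} introduced SBRO matroids and extended to them the theorem of Davies and McDiarmid \cite{DM} on strongly base orderable matroids.

\begin{thm}[B\'erczi and Schwarcz]\label{thm:bs}
If both $M_1$ and $M_2$ are SBRO, then $\beta(M_1\cap M_2)=\max\{\beta(M_1),\beta(M_2)\}$.
\end{thm}

They also verified Conjecture~\ref{conj:ab} when $M_2$ is a partition matroid and $M_1$ is a graphic matroid, a paving matroid or a spike with $\beta(M_1)=2$.

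\paragraph{Our contribution.} We ask how much of Theorem~\ref{thm:bs} survives when its assumption is removed from both matroids, or from one of them.

First, in Section~\ref{sec:general} we prove that any two $k$-coverable matroids satisfy
\[
\beta(M_1\cap M_2)\le k+1000\sqrt k .
\]
Thus Theorem~\ref{thm:bs} holds asymptotically for all matroids. Compared with \cite{AMPSZ}, the dependence on $|E|$ disappears and the exponent drops from $4/5$ to $1/2$. We have not optimized the constant, and the bound improves on Theorem~\ref{thm:ab} only for large $k$.

Second, in Section~\ref{sec:exact} we let $M_1$ be arbitrary and $M_2$ be SBRO. We prove that $\beta(M_1\cap M_2)=\beta(M_2)$ if $\beta(M_1)=2$ and $\beta(M_2)\ge4$, and also if $\beta(M_1)\ge3$ and $\beta(M_2)\ge16(\beta(M_1)-2)$. These are new cases of Conjecture~\ref{conj:ab}, which remains open in general.

Several ingredients come from earlier work. We round fractional solutions in the manner of Beck and Fiala \cite{BF}, and handle matroid constraints by the iterative refinement of Linhares, Olver, Swamy and Zenklusen \cite{LOSZ}. The plan of repeatedly rounding a uniform vector so that the covering numbers of the remainder drop is that of \cite{AMPSZ}. It relies there on the randomized rounding of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}, which breaks long alternating paths at a small loss. Our main new ingredients are a deterministic way of breaking such paths (Lemma~\ref{lem:extract}) and a recursion over parts with prescribed covering numbers (Theorem~\ref{thm:parts}).

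\section{Relaxing the equality: arbitrary pairs of matroids}\label{sec:general}

We write $w(S)=\sum_{e\in S}w_e$, and $\chi_S$ for the characteristic vector of $S$. A coordinate is \textbf{fractional} if it lies strictly between $0$ and $1$. A nonnegative vector $w$ is \textbf{$T$-sparse} in $M$ if $w(S)\le T\,r(S)$ for all $S\subseteq E$, and a set $X$ is $T$-sparse if $\chi_X$ is. The sum of a $T$-sparse and a $T'$-sparse vector is $(T+T')$-sparse. By Edmonds' theorem \cite{Edmonds}, for a positive integer $T$, a set is $T$-sparse if and only if it is $T$-coverable.

A \textbf{decomposition} of $M$ is a partition of $E$ into \textbf{blocks} $G$, each carrying a matroid $M_G$ with rank function $r_G$, such that $\sum_G r_G(S\cap G)\le r(S)$ for all $S\subseteq E$. A vector that is $T$-sparse in every $M_G$ is then $T$-sparse in $M$.

\subsection{Walks and guards}

This subsection recasts the method of \cite{LOSZ} in the form that we need.

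A \textbf{walk} modifies a vector $w\in[0,1]^E$ in steps. Each step replaces $w$ by $w+\varepsilon z$ for some direction $z$ and some $\varepsilon>0$. Every walk comes with a set $F$ of \textbf{live} elements, subject to three conditions: live coordinates are fractional, steps change only live coordinates, and $F$ never gains an element.

Suppose that $w$ is initially $T$-sparse in $M$, where $T>0$. A \textbf{guard} for $(M,T)$ maintains a decomposition of $M$ whose blocks are labeled open or closed. It starts with the single open block $E$ carrying $M$. A subset $S$ of an open block $G$ is \textbf{tight} if $w(S)=T\,r_G(S)$. Before each step, the guard performs the following operations as long as possible.
\begin{enumerate}[label=(G\arabic*)]\itemsep0em
\item If a nonempty proper subset $S$ of an open block $G$ is tight, it replaces $G$ by the open blocks $S$ and $G\setminus S$, carrying $M_G|S$ and $M_G/S$.
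\item If an open block is tight and satisfies the guard's \textbf{closing rule}, it closes the block. Closed blocks are never split or reopened.
\end{enumerate}
The guard then imposes the equation $z(G)=0$ for every tight open block $G$. It interrupts the step as soon as a further subset of an open block becomes tight.

\begin{lem}\label{lem:guard}
For any closing rule, the blocks always form a decomposition of $M$, and $w$ is $T$-sparse in $M_G$ for every open block $G$. The guard allows a step of positive length in every direction satisfying its equations, and it interrupts at most $3|E|$ steps.
\end{lem}
\begin{proof}
Submodularity gives $r_G(X\cap S)+r_G(X\cup S)-r_G(S)\le r_G(X)$ for $X\subseteq G$, so (G1) yields a decomposition. If $S$ is tight and $X\subseteq G\setminus S$, then
\[
w(X)=w(X\cup S)-w(S)\le T\bigl(r_G(X\cup S)-r_G(S)\bigr),
\]
so (G1) preserves sparsity on open blocks.

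When a step starts, the only nonempty tight sets are entire blocks, and the equations keep these tight. Hence the step has positive length and preserves sparsity on open blocks. Each interruption either leads to a split or makes an open block tight, and the latter happens at most once per block. There are at most $|E|$ splits and at most $2|E|$ blocks altogether.
\end{proof}

In the walks below, a step that is not interrupted continues until one of finitely many variables reaches its final value. So the walks are finite, and our only task is to find a nonzero direction at each step.

A guard has \textbf{tolerance} $C>0$ if its closing rule is $\sum_{e\in G\cap F}(1-w_e)<C$.

\begin{lem}\label{lem:tol}
A guard for $(M,T)$ with tolerance $C$ has the following properties.
\begin{enumerate}[label=(\alph*)]\itemsep0em
\item It imposes at most $\frac1C\sum_{e\in F}(1-w_e)$ equations.
\item For every block $G$, the vector $w$ vanishes on the loops of $M_G$, and $w(S)<T\,r_G(S)+C$ for all $S\subseteq G$. In particular, $w$ is always $(T+C)$-sparse in $M$.
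\end{enumerate}
\end{lem}
\begin{proof}
The tight open blocks are disjoint and violate the closing rule, which gives (a). For open blocks, (b) follows from Lemma~\ref{lem:guard}. When a block $G$ is closed, $w$ is $T$-sparse in $M_G$. So the loops of $M_G$ have value $0$ and are not live, and the live coordinates in $G$ can increase by less than $C$ in total.
\end{proof}

As a first application, we split the ground set with a loss of $2$ per part.

\begin{lem}\label{lem:crude}
Let $M_1,M_2$ be $k$-coverable, and let $t_1,\dots,t_K$ be positive integers with $\sum_it_i\ge k+2K$. Then $E$ can be partitioned into possibly empty sets $E_1,\dots,E_K$ such that $E_i$ is $t_i$-coverable in both matroids.
\end{lem}
\begin{proof}
Set $E_i=\emptyset$ if $t_i\le2$. For the other indices let $\tau_i=t_i-2$, so that $\tau=\sum_i\tau_i\ge k$. The constant vector $x^i=(\tau_i/\tau)\chi_E$ is $\tau_i$-sparse in both matroids. Let it be watched by guards for $(M_1,\tau_i)$ and $(M_2,\tau_i)$ with tolerance $3$. We move all vectors $x^i$ simultaneously, keeping $\sum_ix^i=\chi_E$, with the fractional coordinates being live.

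If an element has fractional coordinates, then they sum to $1$. Hence the directions that preserve $\sum_ix^i$ form a space of dimension $d=\sum(1-x^i_e)$, where the sum is over all fractional coordinates. The guards impose at most $2d/3$ equations, so the walk continues until every $x^i$ is the characteristic vector of a set $E_i$.

Let $G$ be a block of a guard of $x^i$, and let $S$ be a nonempty subset of $E_i\cap G$. Lemma~\ref{lem:tol}(b) and integrality give $r_G(S)\ge1$ and $|S|\le\tau_ir_G(S)+2\le t_ir_G(S)$. Thus $E_i$ is $t_i$-sparse in both matroids.
\end{proof}

\subsection{Extracting a fixed fraction}

The next lemma takes a $1/m$ fraction out of $q$ parts at once. The extracted sets satisfy their constraints exactly, while the remainder suffers an error of only $O(\sqrt q)$.

The obstacle is that exact constraints of two matroids may tie the fractional coordinates into long alternating paths, which leave no freedom to control the remainder. We therefore let the two ends of a long subpath move independently, and interpolate between them. Where to cut the subpath is decided only afterwards.

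\begin{lem}\label{lem:extract}
Let $M_1,M_2$ be $k$-coverable, and let $m\ge2$ and $u_1,\dots,u_q\ge1$ be integers. Suppose that $E$ is partitioned into sets $E_1,\dots,E_q$ such that $E_i$ is $mu_i$-coverable in both matroids. Then there is a set $I\subseteq E$ such that, in both matroids, each $I\cap E_i$ is $u_i$-coverable and $E\setminus I$ is $\bigl((1-\frac1m)k+8\sqrt q+22\bigr)$-sparse.
\end{lem}
\begin{proof}
Put $T=(1-\frac1m)k$ and $\ell=\lceil\sqrt q/2\rceil+1\ge2$. We perform two walks.

\paragraph{The first walk.} Start with $x=\frac1m\chi_E$, and use two kinds of guards.
\begin{itemize}\itemsep0em
\item For $j=1,2$, a \textbf{soft guard} for $(M_j,T)$ with tolerance $6\ell+6$ watches $\chi_E-x$.
\item For $j=1,2$ and each $i$, a \textbf{hard guard} for $(M_j|E_i,u_i)$ watches the restriction of $x$ to $E_i$. Its closing rule is that the block contains at most two fractional elements.
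\end{itemize}
Every element lies in exactly two blocks of hard guards, one for each $j$.

The value $x(G)$ of a tight block of a hard guard is an integer. So when $G$ is closed, it contains either no fractional element, or exactly two, say $e$ and $f$, with $x_e+x_f=1$. In the latter case we call $ef$ a \textbf{link} of type $j$. An element lies in at most one link of each type. A new link is \textbf{rigid}, meaning that we maintain the equation $x_e+x_f=1$.

An element is \textbf{fresh} if it is fractional, lies in two links, and does not belong to a ramp as defined next. Before each step, once the hard guards have updated their blocks, we look for distinct fresh elements $e_1,\dots,e_\ell$ forming a path of $\ell-1$ links. As long as such a path exists, we declare it a \textbf{ramp}, with \textbf{ends} $e_1,e_\ell$ and \textbf{inner} elements $e_2,\dots,e_{\ell-1}$. Its $\ell-1$ links cease to be rigid. Write $y_h=x_{e_h}$ for odd $h$ and $y_h=1-x_{e_h}$ for even $h$. From now on we maintain instead
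\begin{equation}\label{eq:ramp}
y_h=\frac{(\ell-h)\,y_1+(h-1)\,y_\ell}{\ell-1}\qquad(h=1,\dots,\ell).
\end{equation}
This holds when the ramp is created, since all $y_h$ are equal at that time. Note that ramps are disjoint, that an inner element lies in no rigid link, and that no element of a ramp lies in an open block of a hard guard.

Let $V$ be the set of fractional elements that are not inner. The live set $F$ consists of $V$ and the inner elements of those ramps that have an end in $V$. By \eqref{eq:ramp}, live coordinates are fractional. The set $F$ never grows, and a direction is determined by its values on $V$.

\begin{cla}\label{cla:dim}
The directions that respect the rigid links, the equations \eqref{eq:ramp} and the hard guards form a space of dimension at least $|F|/(3\ell+3)$.
\end{cla}
\begin{proof}
A rigid link has both or none of its elements in $V$. Consider the multigraph on $V$ formed by the rigid links. The two types alternate, so each component $D$ is an even cycle or a path, possibly a single vertex. Hence the equations of the rigid links leave one free parameter per component. Vertices of degree two are fresh, and no further ramp can be formed, so $|D|\le\ell+1$.

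Let $a(D)$ be the number of ends of ramps in $D$. Let $b(D)$ be the number of pairs $(e,G)$ in which $e\in D$ and $G$ is an open block of a hard guard containing $e$. There are $2|D|$ incidences between elements of $D$ and blocks of hard guards. The edges of $D$ account for at least $2|D|-2$ incidences with closed blocks. Each end of a ramp accounts for one more, through its non-rigid link. Therefore $a(D)+b(D)\le2$.

Each tight open block of a hard guard contains at least three elements of $V$, so these guards impose at most $\sum_Db(D)/3$ equations. The dimension is thus at least
\[
\sum_D\Bigl(1-\frac{b(D)}3\Bigr)\ge\frac13\sum_D\bigl(1+a(D)\bigr).
\]
On the other hand, $|F|\le\sum_D\bigl(|D|+(\ell-2)a(D)\bigr)\le(\ell+1)\sum_D\bigl(1+a(D)\bigr)$.
\end{proof}

Suppose that $V\neq\emptyset$. By Lemma~\ref{lem:tol}(a), the soft guards together impose at most $2x(F)/(6\ell+6)<|F|/(3\ell+3)$ equations. By Claim~\ref{cla:dim}, a nonzero direction remains. We follow it until a guard interrupts or an element of $V$ becomes integral. The walk ends with $V=\emptyset$.

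From here on, $x$ denotes the final vector. It is integral except on inner elements, and $\chi_E-x$ is $(T+6\ell+6)$-sparse in both matroids by Lemma~\ref{lem:tol}(b).

\paragraph{Cutting the ramps.} Consider a ramp $R=(e_1,\dots,e_\ell)$, where now $y_1,y_\ell\in\{0,1\}$. Let $A(1)$ and $A(0)$ be the sets of its elements of odd and even index, respectively. For a \textbf{cut} $c\in\{1,\dots,\ell\}$, define
\[
R_c=\bigl(A(y_1)\cap\{e_h: h<c\}\bigr)\cup\bigl(A(y_\ell)\cap\{e_h: h>c\}\bigr).
\]
This set contains no two consecutive elements of $R$, and it contains an end $e$ only if $x_e=1$. There are $\ell-h$ cuts larger than $h$ and $h-1$ cuts smaller than $h$, so \eqref{eq:ramp} gives
\begin{equation}\label{eq:mean}
\frac1\ell\sum_{c=1}^{\ell}\chi_{R_c}(e)=\Bigl(1-\frac1\ell\Bigr)x_e\qquad(e\in R).
\end{equation}
Let $U$ be the union of the ramps, and let $J=\{e\in E\setminus U: x_e=1\}$.

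\begin{cla}\label{cla:cuts}
Choose any cut $c(R)$ for each ramp $R$, and let $I=J\cup\bigcup_RR_{c(R)}$. Then each $I\cap E_i$ is $u_i$-sparse in both matroids. Moreover, $U$ is $2q$-sparse in both matroids.
\end{cla}
\begin{proof}
Let $G$ be a block of the hard guard for $(M_j|E_i,u_i)$. If $G$ has no link, then it is disjoint from $U$. On such a block, $x$ equals $\chi_I$ and is $u_i$-sparse in $M_G$.

Suppose that $G$ has a link $ef$. Let $x^0$ be the vector at the time $G$ was closed, so $x^0$ is $u_i$-sparse in $M_G$. The other elements of $G$ lie outside $U$ and have kept their integral values. The set $I$ contains at most one of $e$ and $f$. Indeed, either they are consecutive on a ramp, or the link is rigid, in which case $x_e+x_f=1$ and neither is inner. As $x^0_e,x^0_f>0$, every $S\subseteq I\cap G$ satisfies
\[
|S|<x^0(S)+1\le u_ir_G(S)+1 .
\]
By integrality, $|S|\le u_ir_G(S)$. This proves the first statement.

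Finally, $U$ meets a block only in its link, whose two elements are not loops of $M_G$ because $x^0$ is positive on them. Hence each $U\cap E_i$ is $2$-sparse, and $U$ is $2q$-sparse.
\end{proof}

\paragraph{The second walk.} It remains to choose the cuts. For each ramp $R$, keep nonnegative weights $\lambda_{R,1},\dots,\lambda_{R,\ell}$ with sum $1$, and put
\[
w=\chi_E-\chi_J-\sum_R\sum_c\lambda_{R,c}\,\chi_{R_c}.
\]
Initially all weights are $1/\ell$, so $w\le\chi_E-x+\frac1\ell\chi_U$ by \eqref{eq:mean}. By Claim~\ref{cla:cuts}, this vector is $T'$-sparse in both matroids for $T'=T+6\ell+6+2q/\ell$. Let $w$ be watched by new guards for $(M_1,T')$ and $(M_2,T')$ with tolerance $2\ell$.

We change only positive weights, and call $e$ live if $w_e$ is fractional. If $w_e\in\{0,1\}$ for some $e\in R$, then all sets $R_c$ of positive weight agree on $e$, so $w_e$ stays fixed, as required.

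Suppose that exactly $n\ge1$ ramps have more than one positive weight. The possible changes of the weights form a space of dimension at least $n$, while $|F|\le\ell n$. By Lemma~\ref{lem:tol}(a), the two guards together impose fewer than $2\ell n/(2\ell)=n$ equations. We can therefore move until a guard interrupts or a weight becomes zero.

In the end each ramp has a single cut, and $w=\chi_{E\setminus I}$ for a set $I$ as in Claim~\ref{cla:cuts}. By Lemma~\ref{lem:tol}(b), the set $E\setminus I$ is $(T'+2\ell)$-sparse in both matroids. Since $\sqrt q/2\le\ell\le\sqrt q/2+2$, we have
\[
T'+2\ell=T+8\ell+6+2q/\ell\le T+8\sqrt q+22. \qedhere
\]
\end{proof}

\subsection{Partitions with prescribed covering numbers}

We now reduce the total loss in Lemma~\ref{lem:crude} from $2K$ to $O(\sqrt K)$. The induction hypothesis is used twice: to produce the coarse partition needed by Lemma~\ref{lem:extract}, and to partition what is left after the extraction.

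\begin{thm}\label{thm:parts}
Let $M_1,M_2$ be $k$-coverable, and let $t_1,\dots,t_K$ be positive integers with $\sum_it_i\ge k+600\sqrt K$. Then $E$ can be partitioned into possibly empty sets $E_1,\dots,E_K$ such that $E_i$ is $t_i$-coverable in both matroids.
\end{thm}
\begin{proof}
We use induction on $K$. Let $W=\sum_it_i\ge K$. If $\sqrt K\le300$, then $2K\le600\sqrt K$ and Lemma~\ref{lem:crude} applies. If $W\ge2k$, then we distribute the common independent sets given by Theorem~\ref{thm:ab} among the parts. So assume that $\sqrt K>300$ and $W<2k$. Put
\[
Q=\frac K{64}+3,\qquad\sigma=\left\lceil\frac{k+600\sqrt Q}{64}\right\rceil .
\]
As $Q\le K$, we have $W/128<\sigma\le W/64+1$.

Divide a circle of $W$ cells into arcs of lengths $t_1,\dots,t_K$. For a window of $\sigma$ consecutive cells, count the arcs whose first cell lies in the window. The average of this count over all windows is $\sigma K/W$, and shifting the window by one cell changes it by at most one. So some window has count $n=\lceil\sigma K/W\rceil$, and $K/128<n\le K/64+2$.

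Cut the arcs at the two boundaries of this window. Denote the lengths of the pieces inside the window by $u_1,\dots,u_q$, and of those outside by $t'_1,\dots,t'_{K'}$. Then $\sum_iu_i=\sigma$, $\sum_it'_i=W-\sigma$, and
\[
q\le n+1\le Q<K,\qquad K'\le K-n+1\le K-\frac K{128}+1<K .
\]
It suffices to partition $E$ according to the lengths of these pieces, since we can then merge the sets that belong to the same arc.

We have $\sum_i64u_i=64\sigma\ge k+600\sqrt q$. By induction, $E$ has a partition into $q$ sets, the $i$th of which is $64u_i$-coverable in both matroids. Apply Lemma~\ref{lem:extract} with $m=64$. The resulting set $I$ splits into the sets required for $u_1,\dots,u_q$, and $E\setminus I$ is $k'$-coverable in both matroids for an integer $k'\le\frac{63}{64}k+8\sqrt Q+23$.

It remains to apply induction to $E\setminus I$ and $t'_1,\dots,t'_{K'}$, for which we need $W-\sigma-k'\ge600\sqrt{K'}$. Since $\sqrt K>300$, we have $\sqrt Q\le0.126\sqrt K$, and hence
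\[
W-\sigma-k'\ge600\sqrt K-\Bigl(\frac{600}{64}+8\Bigr)\sqrt Q-24\ge600\sqrt K-2.19\sqrt K-24 .
\]
On the other hand,
\[
600\bigl(\sqrt K-\sqrt{K'}\bigr)\ge\frac{300(K-K')}{\sqrt K}\ge2.34\sqrt K-1\ge2.19\sqrt K+24 .
\]
The two estimates together give the required inequality.
\end{proof}

\subsection{Applications for covering problems}

Our main result is the case in which every $t_i$ equals $1$.

\begin{thm}\label{thm:main}
Let $M_1$ and $M_2$ be loopless matroids on the same ground set, and let $k=\max\{\beta(M_1),\beta(M_2)\}$. Then $\beta(M_1\cap M_2)\le k+1000\sqrt k$.
\end{thm}
\begin{proof}
For $k\le10^6$ this follows from Theorem~\ref{thm:ab}. Otherwise let $K=\lfloor k+1000\sqrt k\rfloor\le2k$. Then $600\sqrt K\le849\sqrt k\le K-k$, so Theorem~\ref{thm:parts} applies with $t_1=\dots=t_K=1$.
\end{proof}

Given bases $B_1,\dots,B_n$ of a rank-$n$ matroid, made disjoint by taking parallel copies, a \textbf{transversal basis} is a basis with one element from each $B_i$. Rota's conjecture says that $n$ transversal bases cover $B_1\cup\dots\cup B_n$. The following improves the bounds $(1+o(1))n$ of \cite{MS} and $n+O(n^{4/5}\log^{1/5}n)$ of \cite{AMPSZ}.

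\begin{cor}
Any $n$ bases of a rank-$n$ matroid can be covered by at most $n+1000\sqrt n$ transversal bases.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} to the restriction of the matroid to $B_1\cup\dots\cup B_n$ and the partition matroid with classes $B_1,\dots,B_n$. A common independent set that misses some $B_i$ has fewer than $n$ elements, so it can be augmented from $B_i$. Hence each common independent set extends to a transversal basis.
\end{proof}

\section{Relaxing one of the matroids: exact coverings}\label{sec:exact}

In this section only one matroid satisfies an exchange assumption. A matching on a set $X$ is a family of disjoint pairs in $X$, and a subset of $X$ is \textbf{stable} if it contains none of the pairs. We use the following property of a matroid $N$.
\begin{enumerate}[label=(M)]
\item Every $2$-coverable set $X$ has a matching whose stable sets are all independent in $N$.
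\end{enumerate}
SBRO matroids satisfy (M), as is implicit in \cite{BS23}. Indeed, extend two independent sets covering $X$ to bases $A,B$, and take those pairs $\{a,\varphi(a)\}$ from the definition that lie in $X$. Every stable set is then contained in one of the bases $(A'\setminus Y)\cup\varphi(Y)$.

Property (M) is inherited by restrictions. It also implies that every $2s$-coverable set has a matching whose stable sets are $s$-coverable. To see this, partition the set into $s$ sets that are $2$-coverable, and take the union of their matchings.

\subsection{Halving along a matching}

The next lemma is another instance of iterative refinement \cite{LOSZ}. The observation behind part (b), that the remaining circuits can be covered by a matching, is due to Arndt et al.\ \cite{AMPSZ}.

\begin{lem}\label{lem:half}
Let $T$ be a positive integer, $M$ a $2T$-coverable matroid, and $P$ a matching on $E$. Then $E$ can be partitioned into two stable sets $X_1,X_2$ of $P$ such that, for $i=1,2$,
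\begin{enumerate}[label=(\alph*)]\itemsep0em
\item $X_i$ is $(T+1)$-coverable in $M$, and
\item if $T=1$, then $X_i$ has a matching $P_i$ whose stable sets are independent in $M$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with $x=\frac12\chi_E$, and let the fractional elements be live. Each of $x$ and $\chi_E-x$ is watched by a guard for $(M,T)$ with tolerance $2$, and we maintain $x_e+x_f=1$ for $ef\in P$.

Suppose that $F\ne\emptyset$. The matching imposes at most $|F|/2$ equations on the live coordinates. The guards impose at most $\frac12\sum_{e\in F}(1-x_e)+\frac12\sum_{e\in F}x_e=|F|/2$. If there are exactly $|F|$ equations, then $F$ is covered both by the pairs of $P$ and by the tight open blocks of the first guard. Each of these two families of equations then sums to $z(F)=0$, so the equations are linearly dependent. In either case a nonzero direction exists.

The walk ends with $x=\chi_{X_1}$ and $\chi_E-x=\chi_{X_2}$, where both sets are stable in $P$. Let $G$ be a block of the guard that belongs to $X_i$. By Lemma~\ref{lem:tol}(b) and integrality, $X_i\cap G$ contains no loop of $M_G$, and its subsets satisfy $|S|\le T\,r_G(S)+1$. This gives (a).

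If $T=1$, then $X_i\cap G$ contains at most one circuit of $M_G$, and such a circuit has at least two elements. Form $P_i$ by choosing a pair from each of these circuits. A stable set of $P_i$ is independent in every $M_G$, and hence in $M$.
\end{proof}

We combine this with the two-matchings argument of Davies and McDiarmid \cite{DM}.

\begin{lem}\label{lem:quarter}
Let $M$ be $2$-coverable, and let $N$ be a $4s$-coverable matroid on the same ground set satisfying {\rm(M)}. Then $E$ can be partitioned into four sets that are independent in $M$ and $s$-coverable in $N$.
\end{lem}
\begin{proof}
Take a matching $P$ on $E$ whose stable sets are $2s$-coverable in $N$. Let $X_i$ and $P_i$ be given by Lemma~\ref{lem:half} with $T=1$. As $X_i$ is $2s$-coverable in $N$, it has a matching $P_i'$ whose stable sets are $s$-coverable in $N$. The union of the matchings $P_i$ and $P_i'$ is a bipartite graph on $X_i$. The color classes of these two graphs are the four required sets.
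\end{proof}

\subsection{One strongly base reorderable matroid}

\begin{thm}\label{thm:exact}
Let $M_1$ be an arbitrary loopless matroid, and let $M_2$ be a loopless SBRO matroid on the same ground set. Suppose that either
\begin{enumerate}[label=(\alph*)]\itemsep0em
\item $\beta(M_1)=2$ and $\beta(M_2)\ge4$, or
\item $\beta(M_1)\ge3$ and $\beta(M_2)\ge16(\beta(M_1)-2)$.
\end{enumerate}
Then $\beta(M_1\cap M_2)=\beta(M_2)$.
\end{thm}
\begin{proof}
Call $(p,k)$ \textbf{good} if $\beta(M\cap N)\le k$ whenever $M$ is $p$-coverable and $N$ is a $k$-coverable matroid satisfying (M).

First, if $(p,k)$ is good, then so is $(p,k+1)$. The argument is the one used for matroidally colorable graphs in \cite{BS23}. Partition $E$ into independent sets $I_1,\dots,I_{k+1}$ of $N$. Repartition $I_1\cup\dots\cup I_k$ into common independent sets $S_1,\dots,S_k$. Then keep $S_1$, and repartition $S_2\cup\dots\cup S_k\cup I_{k+1}$ into $k$ common independent sets.

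Lemma~\ref{lem:quarter} with $s=1$ shows that $(2,4)$ is good, which proves the theorem in case (a).

Next, $(4,16)$ is good. Indeed, if $M$ is $4$-coverable, then the union matroid $M\vee M$ is $2$-coverable. Applying Lemma~\ref{lem:quarter} to it with $s=4$ gives four sets that are $2$-coverable in $M$ and $4$-coverable in $N$. Each of them splits into four common independent sets.

Finally, if $(T+1,k)$ is good, then so is $(2T,2k)$. This follows from Lemma~\ref{lem:half}(a), applied with a matching whose stable sets are $k$-coverable in $N$. By induction, $(2^j+2,2^{j+3})$ is good for every $j\ge1$.

In case (b), let $p=\beta(M_1)$, and let $j\ge1$ be the least integer with $p\le2^j+2$. Then $2^j\le2(p-2)$, so $2^{j+3}\le16(p-2)\le\beta(M_2)$. Hence $(p,\beta(M_2))$ is good.
\end{proof}

Some condition on the covering numbers is necessary, as the example of $M(K_4)$ shows. For $\beta(M_1)=2$ only one value remains undecided.

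\begin{cor}\label{cor:two}
Conjecture~\ref{conj:ab} holds if $M_1$ is any matroid with $\beta(M_1)=2$ and $M_2$ is an SBRO matroid with $\beta(M_2)\ne3$.
\end{cor}
\begin{proof}
The case $\beta(M_2)=1$ is trivial. For $\beta(M_2)=2$, the required bound $\beta(M_1\cap M_2)\le3$ is proved in \cite{ABZ}. Otherwise Theorem~\ref{thm:exact}(a) applies.
\end{proof}

\section{Conclusions}

The equality in Theorem~\ref{thm:bs} holds for all pairs of matroids up to an error of $O(\sqrt k)$. It holds exactly when only the matroid with the much larger covering number is SBRO.

The square root arises in Lemma~\ref{lem:extract}, where the loss $q/\ell$ from cutting the ramps is balanced against a tolerance of order $\ell$. A better discrepancy bound at this point would be a natural next step towards Conjecture~\ref{conj:ab}.

\begin{qu}
Is $\beta(M_1\cap M_2)\le k+o(\sqrt k)$ for all $k$-coverable matroids? Is the error bounded by a constant?
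\end{qu}

The case excluded in Corollary~\ref{cor:two} is known when $M_2$ is a partition matroid and $M_1$ is graphic, paving or a spike \cite{BS23}. Our argument halves twice, so it does not reach three sets.

\begin{qu}
If $\beta(M_1)=2$ and $M_2$ is an SBRO matroid with $\beta(M_2)=3$, is $\beta(M_1\cap M_2)=3$?
\end{qu}

Finally, Theorem~\ref{thm:exact} uses the exchange assumption only to halve $M_2$ without loss.

\begin{qu}
Is there a constant $C$ such that $\beta(M_1\cap M_2)=\beta(M_2)$ for all pairs of matroids with $\beta(M_2)\ge C\beta(M_1)$?
\end{qu}

\end{document}
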